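\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\numberwithin{thm}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bX}{\mathbf{X}}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Digits of polynomial orbits]{Polynomial Orbits Have Unboundedly Many Nonzero Digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\in\Z[x]$ have degree at least $2$, and let $a$ be an integer with infinite orbit. We prove that the number of nonzero digits of $f^n(a)$ in any base tends to infinity with $n$, apart from explicit exceptions modelled on the Fermat numbers. This applies, for example, to Sylvester's sequence in every base. It follows from an approximation theorem over number fields: unless $f$ is conjugate to a power map or, up to sign, to a Chebyshev polynomial, the terms of an escaping orbit are badly approximated by sums of boundedly many powers of a fixed number. The main tool is a version of Roth's theorem in which the target moves through infinitely many number fields.
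\end{abstract}

\keywords{Arithmetic Dynamics, Digits, Product Theorem}
\subjclass[2020]{37P05; 11A63, 11J68, 11J87}

\maketitle

\section{Introduction}

Let $f\in\Z[x]$ be a polynomial of degree $d\geq 2$, let $f^n$ be its $n$th iterate, and let $a$ be an integer whose orbit under $f$ is infinite. Fix a base $b\geq 2$. The integer $f^n(a)$ has on the order of $d^n$ digits, and one may ask whether all but boundedly many of them can be zero for infinitely many $n$. This happens in base $2$ for the Fermat numbers $2^{2^n}+1$, which form an orbit of $(x-1)^2+1$. One expects it never to happen for a typical orbit, such as Sylvester's sequence $2,3,7,43,1807,\dots$, which comes from $x^2-x+1$.

For linear recurrences the answer is classical. Senge and Straus \cite{SS} showed that the number of nonzero digits of $a^n$ tends to infinity when $a$ and $b$ are multiplicatively independent. Stewart \cite{St} made this effective using linear forms in logarithms, and extended it to linear recurrences with a dominant root. A polynomial orbit grows like $\Theta^{d^n}$, but in general $\Theta$ is transcendental \cite{BB}, so Stewart's method does not apply. Another approach is to regard $f^n(a)$ as a value of a polynomial. Here the Subspace Theorem gives results when there are very few digits, or when the gaps between them are proportional to the length of the number \cite{CZ1,CZ2}. Even for perfect powers, the case of four digits is difficult \cite{BBM,CZ3}. The obstacle is that a gap may tend to infinity much more slowly than the length. We know of no earlier result for general polynomial orbits that allows an arbitrary number of digits.

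The following theorem answers the question. A \emph{digit change} is a pair of adjacent digits that are different.

\begin{thm}\label{thm: digits}
Let $f\in\Z[x]$ have degree $d\geq 2$, let $a\in\Z$ have infinite orbit, and let $b\geq 2$ be an integer. Exclude the case where $f(x)=\alpha(x-\beta)^d+\beta$ and $|\alpha(a-\beta)^{d-1}|$ is a rational power of $b$. Then the number of nonzero digits of $|f^n(a)|$ in base $b$ tends to infinity with $n$.

More precisely, let $\ell_n$ be the number of digits of $|f^n(a)|$ and let $0<\epsilon\leq 1$. Then the number of digit changes among the leading $\lceil\epsilon\ell_n\rceil$ digits tends to infinity.
\end{thm}

The general result needs two definitions. Let $K$ be a number field, let $|\cdot|$ be the absolute value at a place $v$ of $K$, and let $h$ be the absolute logarithmic height. A polynomial of degree $d$ is \emph{special} if it is linearly conjugate over $\Kbar$ to $x^d$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial. For $C>0$, we call $(u_1,\dots,u_r)\in(K^\times)^r$ a \emph{$C$-chain} if
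\[
h(z)\leq C\,\bigl|\log|z|\bigr|\qquad\text{for every $z$ of the form $u_i$ or $u_i/u_j$.}
\]
If $|b|\neq 1$, every tuple of powers of $b$ is a $C$-chain with $C$ depending only on $b$ and $v$. At the real place of $\Q$, positive integers with $u_r\mid u_{r-1}\mid\dots\mid u_1$ form a $1$-chain. Nothing is assumed about the relative sizes of the gaps $\log|u_i/u_j|$.

\begin{thm}\label{thm: main}
Let $f\in K[x]$ have degree $d\geq 2$, and suppose that $f$ is not special. Let $a\in K$ satisfy $|f^n(a)|\to\infty$. Let $\Gamma$ be a finitely generated subgroup of $K^\times$, let $c_1,\dots,c_r\in K$, and let $C,\epsilon>0$. Then for all sufficiently large $n$, the inequality
\begin{equation}\label{eq: main}
\bigl|f^n(a)-(c_1u_1+\dots+c_ru_r)\bigr|\geq|f^n(a)|^{1-\epsilon}
\end{equation}
holds for every $C$-chain $(u_1,\dots,u_r)\in\Gamma^r$.
\end{thm}

For special polynomials there is exactly one obstruction, a multiplicative relation between $\Gamma$ and the growth constant of the orbit. This is Theorem \ref{thm: special}. All of our results are unconditional, but they are ineffective.

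Fuchs and Zannier \cite{FZ} proved that the number of terms needed to write the $n$th iterate of a rational function tends to infinity, with exceptions coming from power maps and Chebyshev polynomials. Theorem \ref{thm: main} gives an arithmetic analog for polynomials, in which the variable is replaced by an algebraic number.

\begin{cor}\label{cor: sums}
Let $f\in K[x]$ be a polynomial of degree at least $2$ that is not special, and let $a\in K$ have infinite orbit. Let $b\in K^\times$ and $c_1,\dots,c_r\in K$. Then there are only finitely many $n$ for which
\[
f^n(a)=c_1b^{e_1}+\dots+c_rb^{e_r}
\]
has a solution in integers $e_1,\dots,e_r$.
\end{cor}

Taking $b=(1+\sqrt5)/2$, we see for instance that such an orbit contains only finitely many sums of a given number of Fibonacci numbers.

The proof starts from a device of Silverman \cite{Si}: write $f^n(a)=f^k(y)$ with $k$ large and fixed, and use the large degree $q=d^k$. If \eqref{eq: main} fails, then $y$ divided by an element of $\Gamma$ is close to a $q$th root of the leading part of the sum. This root has small height, but it lies in a number field that varies with $n$, so Roth's theorem with moving targets \cite{Vo} is not available. In Lemma \ref{normal form} we factor the leading part as $\prod(1+t_j)$, where each $t_j$ is very close to $0$ and the heights of the $t_j$ have different orders of magnitude. In Proposition \ref{criterion} we treat the $t_j$ as additional variables and gain from the degree of the Kummer cover. The construction follows the methods of Roth and of Faltings and W\"ustholz \cite{FW}, and the zero estimate is Faltings' product theorem \cite{Fa,Ev}. The use of roots of numbers close to $1$ goes back to Thue and Siegel (see \cite{Bo}), and the gain from a cover that is unramified at the point being approximated is in the spirit of McKinnon and Roth \cite{MR}. Lemma \ref{no small gaps} concludes that there are no factors $1+t_j$. The remaining case is handled in Lemma \ref{one term} with the Subspace Theorem, as in Corvaja and Zannier \cite{CZ1,CZ2}.

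\section{Preliminaries}\label{background}

Throughout, $K$ is a number field of degree $g$ and $v$ is a place of $K$. We extend $v$ to $\Kbar$, write $\C_v$ for the completion of $\Kbar$, and write $|\cdot|$ for $|\cdot|_v$. A root of a power series with constant term $1$ always means the root with constant term $1$.

\subsection{Heights}
For a place $w$ of a number field $E$, let $|\cdot|_w$ extend the usual real or $p$-adic absolute value, and put $N_w=[E_w:\Q_w]/[E:\Q]$. Then $h(z)=\sum_wN_w\log\max(1,|z|_w)$ for $z\in E$. The height of a tuple will mean the largest height of its entries. The height $h(R)$ of a nonzero polynomial is the projective height of its vector of coefficients. Liouville's inequality states that
\begin{equation}\label{liouville}
\bigl|\log|z|\bigr|\leq[E:\Q]\,h(z)\qquad(z\in E^\times).
\end{equation}
If $z$ is a root of a nonzero polynomial $R$ in one variable, then
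\begin{equation}\label{root}
h(z)\leq h(R)+\log 2.
\end{equation}
For polynomials of bounded degree and height at most $H$, factors, products, resultants and discriminants have height $O(H+1)$. See \cite[Chapter 1]{BG} for these facts.

We say that $z\in K$ is \emph{$\eta$-small} if $|z|\leq\exp(-\eta h(z))$.

We use Siegel's lemma in the following form \cite[Theorem 2.9.19]{BG}.

\begin{lem}\label{siegel}
Consider $U'$ linear forms in $U$ variables, with coefficients in a number field $E$ and of height at most $H$. If $U\geq 2[E:\Q]U'$, then they have a common zero in $\Z^U\setminus\{0\}$ whose entries have usual absolute value at most $\sqrt U\exp(H)$.
\end{lem}

\subsection{Algebraic power series}
Let $\psi=\sum a_i\tau^i$ have coefficients in a number field $E$. Put $\varepsilon_w=2$ if $w$ is archimedean and $\varepsilon_w=1$ otherwise, and define
\[
A_w(\psi)=\varepsilon_w\max\Bigl(1,\sup_i|a_i|_w^{1/(i+1)}\Bigr),\qquad
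\sigma(\psi)=\sum_wN_w\log A_w(\psi).
\]
The number $\sigma(\psi)$ does not depend on $E$, and $\log A_v(\psi)\leq[E:\Q]\sigma(\psi)$. For $0\leq j\leq q$, there are at most $2^{i+q}$ ways to write $i$ as an ordered sum of $j$ nonnegative integers. Hence
\begin{equation}\label{powers}
\bigl|\text{coefficient of $\tau^i$ in $\psi^j$}\bigr|_w\leq A_w(\psi)^{i+q}.
\end{equation}
The next statement is the quantitative form of Eisenstein's theorem \cite{DP,BiBo}.

\begin{lem}\label{eisenstein}
For every $B$ there is a constant $C_B$ with the following property. If $\psi\in\Kbar[[\tau]]$ satisfies $R(\tau,\psi)=0$ for a nonzero $R\in\Kbar[X,Y]$ of degree at most $B$, then the coefficients of $\psi$ lie in a number field and $\sigma(\psi)\leq C_B(h(R)+1)$.
\end{lem}

\subsection{The product theorem and the Subspace Theorem}
We need the following case of the arithmetic product theorem of Faltings \cite[Section 3]{Fa}. Explicit versions are proved in \cite{Ev,Re}.

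\begin{prop}\label{product}
Let $p\geq2$ and $\delta>0$. There is a constant $C_0=C_0(p,\delta)$ with the following property. Let $\bX_1,\dots,\bX_p$ be blocks of one or two variables, and let $d_1,\dots,d_p$ be positive integers with $d_j/d_{j+1}\geq C_0$. Let $Q\in K[\bX_1,\dots,\bX_p]$ be nonzero, of total degree at most $d_j$ in $\bX_j$. Suppose that all derivatives $\partial_{\bX_1}^{\beta_1}\cdots\partial_{\bX_p}^{\beta_p}Q$ with $\sum_j|\beta_j|/d_j<\delta$ vanish at a $K$-rational point $(\bt_1,\dots,\bt_p)$, where $|\beta_j|$ is the order of the multi-index $\beta_j$. Then for some $j$ there is a nonzero $G\in K[\bX_j]$ such that
\[
G(\bt_j)=0,\qquad\deg G\leq C_0,\qquad d_jh(G)\leq C_0(d_1+h(Q)).
\]
\end{prop}

In the usual formulation, some $\bt_j$ lies on a proper subvariety $Z_j$ of the $j$th projective space. Both $Z_j$ and its field of definition over $K$ have bounded degree, and $d_jh(Z_j)\ll d_1+\dots+d_p+h(Q)$. In our case $Z_j$ is a point or a plane curve, and we take for $G$ the norm to $K$ of one of its equations.

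Let $\bt_n\in K^s$ be a sequence with $h(\bt_n)\to\infty$. We call it \emph{free} if for every $B$ there is a $c>0$ such that, for all large $n$, no nonzero polynomial over $K$ of degree at most $B$ and height at most $c\,h(\bt_n)$ vanishes at $\bt_n$. Subsequences of free sequences are free. By \eqref{root}, the condition is automatic if $s=1$. If a sequence is not free, then along a subsequence $\bt_n$ is a zero of a nonzero polynomial over $K$ of bounded degree and height $o(h(\bt_n))$.

We also use the Subspace Theorem of Schmidt and Schlickewei \cite[Section 7.2]{BG}.

\begin{prop}\label{subspace}
Let $\Sigma$ be a finite set of places of $K$ that contains the archimedean ones, each extended to $\Kbar$. For $w\in\Sigma$, let $L_{w,1},\dots,L_{w,s}$ be independent linear forms in $s$ variables over $\Kbar$. Let $\delta>0$. The $\Sigma$-integral vectors $\bx\in K^s$ with
\[
\prod_{w\in\Sigma}\prod_{i=1}^s|L_{w,i}(\bx)|_w^{N_w}\leq\exp(-\delta h(\bx))
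\]
lie in finitely many proper subspaces of $K^s$.
\end{prop}

\subsection{The B\"ottcher coordinate}\label{bottcher}
Let $f\in K[x]$ have degree $d\geq2$. There is a Laurent series $\phi$ in $1/x$, with algebraic coefficients and a simple pole at infinity, such that $\phi(f(x))=\phi(x)^d$. We write its compositional inverse as
\[
\chi(W)=\sum_{j\leq1}\alpha_jW^j.
\]
Both series converge near infinity in $\C_v$; see \cite{DGKNTY} for the nonarchimedean case. The series $\chi$ is a Laurent polynomial if $f$ is special, and is transcendental otherwise \cite{BB}.

Put $x_n=f^n(a)$ and suppose that $|x_n|\to\infty$. Fix a large $n_0$ and let $\Theta=\phi(x_{n_0})$. Then $|\Theta|>1$, and for $n\geq n_0$ we have
\begin{equation}\label{theta}
\phi(x_n)=\Theta^{d^{n-n_0}},\qquad x_n=\chi\bigl(\Theta^{d^{n-n_0}}\bigr).
\end{equation}
Thus $\log|x_n|\asymp d^n$. Since $h(x_n)=O(d^n)$, it follows from \eqref{liouville} that $h(x_n)\asymp d^n$. In particular, there is an $\eta_0>0$ such that
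\begin{equation}\label{eta0}
\text{$1/x_n$ is $\eta_0$-small for all large $n$.}
\end{equation}

\section{A criterion for irrationality}

Let $s,D\geq1$ be integers and let $0<\eta\leq1$. In this section $n$ runs through an infinite set of positive integers. For $1\leq i\leq s$, suppose we are given an integer $e_i\geq1$ and, for each $n$, the following data:
\begin{itemize}
\item a number $t_{i,n}\in K^\times$, and $\theta_{i,n}\in\C_v$ with $\theta_{i,n}^{e_i}=t_{i,n}$;
\item a finite extension $E_{i,n}$ of $K$ in $\Kbar$ with $e_i[E_{i,n}:K]\leq D$;
\item a power series $\psi_{i,n}\in E_{i,n}[[\tau]]$ with constant term $1$.
\end{itemize}
Write $h_{i,n}=h(t_{i,n})$. We make the following assumptions.
\begin{itemize}
\item[(a)] Each $t_{i,n}$ is $\eta$-small, and $h_{i,n}\to\infty$.
\item[(b)] The set $\{1,\dots,s\}$ is divided into consecutive blocks of one or two indices. We have $h_{i,n}\asymp h_{i',n}$ if $i$ and $i'$ are in the same block, and $h_{i,n}=o(h_{i',n})$ if $i$ is in an earlier block than $i'$. For each block $I$, the sequence $(t_{i,n})_{i\in I}$ is free.
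\item[(c)] We have $R_{i,n}(\tau^{e_i},\psi_{i,n})=0$ for a nonzero $R_{i,n}\in K[X,Y]$ of bounded degree and height $o(h_{i,n})$.
\end{itemize}
By Lemma \ref{eisenstein}, $\sigma(\psi_{i,n})=o(h_{i,n})$. So by (a), for large $n$ the series $\psi_{i,n}$ converges on $|\tau|\leq2|\theta_{i,n}|$, and $\psi_{i,n}(\theta_{i,n})\to1$. We may therefore form the Taylor series
\[
\tilde\psi_{i,n}(Z)=\frac{\psi_{i,n}\bigl(\theta_{i,n}(1+Z/t_{i,n})^{1/e_i}\bigr)}{\psi_{i,n}(\theta_{i,n})}.
\]
Our last two assumptions are these.
\begin{itemize}
\item[(d)] We have $\tilde\psi_{i,n}\in K[[Z]]$ for all large $n$.
\item[(e)] We have $e_1=1$ and $\psi_{1,n}=(1+\tau)^{1/q}$, where $q$ is a fixed integer with $q\geq2(24gD/\eta)^s$.
\end{itemize}
The lower bound for $q$ does not involve the degrees in (c), or the number $\gamma$ below. This is essential in the application.

\begin{prop}\label{criterion}
Assume \textup{(a)--(e)}, and let $\gamma\in\Kbar^\times$. Then
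\[
\xi_n=\gamma\prod_{i=1}^s\psi_{i,n}(\theta_{i,n})
\]
lies in $K$ for only finitely many $n$.
\end{prop}

\begin{proof}
Suppose not, and discard all $n$ with $\xi_n\notin K$. By \eqref{root}, the polynomial $R_{i,n}(t_{i,n},Y)$ is nonzero for large $n$, so its root $\psi_{i,n}(\theta_{i,n})$ is algebraic of height $O(h_{i,n})$. The series $Y=\tilde\psi_{i,n}$ satisfies $R_{i,n}(t_{i,n}+Z,\psi_{i,n}(\theta_{i,n})Y)=0$. Lemma \ref{eisenstein} now gives
\begin{equation}\label{tilde}
\sigma(\tilde\psi_{i,n})=O(h_{i,n}).
\end{equation}

Fix $M\geq2$ with $2^M\geq2[K(\gamma):\Q]$, and put $S=sM$ and $\kappa=8g/\eta$. We use two parameters $0<\rho\leq\delta\leq1$. The value of $\delta$ is fixed in Step 3, and that of $\rho$ in Step 5. Choose indices $1/\rho\leq n_1<\dots<n_M$. We write $k$ for one of the $S$ pairs $(i,l)$, and put $t_k=t_{i,n_l}$, with similar notation for the other data. Each $n_l$ contributes its own blocks. List all of them in order, first by $l$ and then as in (b), and let $H_1,\dots,H_p$ be their heights. By taking $n_1$ large, and each $n_{l+1}$ large in terms of $n_l$, we arrange that
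\begin{equation}\label{choice}
1\leq\rho h_k,\qquad\sigma(\psi_k)\leq\rho h_k,\qquad H_j\leq\rho H_{j+1}.
\end{equation}
Finally, let $\Lambda$ be large in terms of all these choices. From now on, implied constants are independent of $\delta$, $\rho$, the $n_l$ and $\Lambda$. Any term that is $o(\Lambda)$ as $\Lambda\to\infty$, with the other choices fixed, will be absorbed into $O(\rho\Lambda)$.

\smallskip
\emph{Step 1: the auxiliary function.}
Take independent variables $\tau_k$, and put
\[
X_k=\tau_k^{e_k},\qquad\Psi_l=\gamma\prod_{i=1}^s\psi_{(i,l)}(\tau_{(i,l)}).
\]
We look for a power series
\[
\Phi=\sum_{\bj\in\{0,\dots,q-1\}^M}P_\bj(X)\,\Psi_1^{j_1}\cdots\Psi_M^{j_M},
\]
where $P_\bj\in\Z[X]$ has degree at most $\Lambda/h_k$ in $X_k$. Give the monomial $\tau^\mu$ the weight $\wt(\mu)=\sum_k\mu_kh_k/e_k$. We require that $\Phi$ contain no monomial of weight at most $\kappa S\Lambda$.

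Let $\Omega=\prod_k(\Lambda/h_k)$. There are at least $q^M\Omega$ unknown coefficients. As $\Lambda\to\infty$, the number of equations is asymptotic to the volume of a simplex, namely
\[
\frac{(\kappa S)^S}{S!}\,\Omega\prod_ke_k<(3\kappa)^S\,\Omega\prod_ke_k.
\]
The equations are defined over a field of degree at most $[K(\gamma):\Q]\prod_k[E_k:K]$. By (e), this degree times the number of equations is at most
\[
[K(\gamma):\Q](3\kappa D)^{sM}\Omega\leq[K(\gamma):\Q](q/2)^M\Omega\leq\tfrac12q^M\Omega.
\]
By \eqref{powers}, the coefficient of $\tau^\mu$ in $\Phi$ is a linear form in the unknowns whose coefficients have $w$-adic absolute value at most
\begin{equation}\label{coefficients}
\max(1,|\gamma|_w)^{qM}\prod_kA_w(\psi_k)^{\mu_k+q}.
\end{equation}
By \eqref{choice}, each equation has height $O(\rho\Lambda)$. Lemma \ref{siegel} gives polynomials $P_\bj$, not all zero, whose coefficients are bounded by $\exp(O(\rho\Lambda))$.

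The series $\Phi$ is not zero. Otherwise, taking the coefficient of a suitable monomial in the variables $\tau_{(i,l)}$ with $i>1$, we would find that the $q^M$ products $\prod_l(1+\tau_{(1,l)})^{j_l/q}$ are linearly dependent over $\Kbar(\tau_{(1,1)},\dots,\tau_{(1,M)})$. But they form a basis of a Kummer extension of degree $q^M$.

\smallskip
\emph{Step 2: an upper bound.}
Choose $c\in|\C_v^\times|$ with $c\leq1/2$ such that, for every $e\leq D$, the series $(1+Z)^{1/e}$ converges and is bounded by $2$ on $|Z|\leq c$. Substitute
\[
\tau_k=\theta_k(1+Z_k/t_k)^{1/e_k},\qquad\text{so that}\qquad X_k=t_k+Z_k.
\]
On the polydisc $|Z_k|\leq c|t_k|$ we have $|\tau_k|\leq2\exp(-\eta h_k/e_k)$. Also $\log A_v(\psi_k)\leq gD\rho h_k$. Hence, if $\rho$ is small enough,
\[
A_v(\psi_k)|\tau_k|\leq\tfrac12\exp\bigl(-\eta h_k/(2e_k)\bigr).
\]
All monomials of $\Phi$ have weight greater than $\kappa S\Lambda$, and $\eta\kappa/2=4g$. Summing the series with the help of \eqref{coefficients}, we find that $\log|\Phi|\leq-4gS\Lambda+O(\rho\Lambda)$ on the polydisc.

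Write $\Phi=\sum_\beta a_\beta Z^\beta$, and suppose that
\begin{equation}\label{index}
\sum_k\beta_kh_k\leq\delta\Lambda.
\end{equation}
Since $|t_k|\geq\exp(-gh_k)$, Cauchy's inequality gives
\begin{equation}\label{upper}
\log|a_\beta|\leq-4gS\Lambda+O(\delta\Lambda).
\end{equation}

\smallskip
\emph{Step 3: vanishing.}
In the variables $Z_k$ we have
\[
\Phi=\sum_\bj P_\bj(t+Z)\prod_{l=1}^M\Bigl(\xi_{n_l}\prod_{i=1}^s\tilde\psi_{(i,l)}(Z_{(i,l)})\Bigr)^{j_l}.
\]
So $a_\beta\in K$, by (d). Each $\tilde\psi_k$ involves only the variable $Z_k$. By \eqref{powers}, at a nonarchimedean place $w$ we therefore have
\[
|a_\beta|_w\leq\prod_l\max(1,|\xi_{n_l}|_w)^q\prod_k\max(1,|t_k|_w)^{\Lambda/h_k}A_w(\tilde\psi_k)^{\beta_k+q}.
\]
At an archimedean place the same bound holds with an extra factor $\exp(O(\rho\Lambda))$. This factor accounts for the coefficients of the $P_\bj$, the number of terms, and binomial coefficients, which are at most $2^{\Lambda/h_k}\leq2^{\rho\Lambda}$. By \eqref{tilde} and \eqref{index},
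\[
h(a_\beta)\leq S\Lambda+O(\delta\Lambda).
\]
If $a_\beta\neq0$, then $\log|a_\beta|\geq-gS\Lambda-O(\delta\Lambda)$ by \eqref{liouville}. We now fix $\delta$ so small that this contradicts \eqref{upper}. Thus $a_\beta=0$ whenever \eqref{index} holds.

\smallskip
\emph{Step 4: passing to a polynomial.}
Let $r_k\in K[X_k]$ be the leading coefficient of $R_k(X_k,Y)$ with respect to $Y$. Then $r_k\psi_k$ is a root of a monic polynomial $R_k^*\in K[X_k][Y]$ of bounded degree. The algebra
\[
\mathcal A=K(\gamma)[X][(Y_k)_k]\big/\bigl(R_k^*(Y_k)\bigr)_k
\]
is free over $K[X]$ of some rank $\Delta=O(1)$. It maps to the ring of power series in the $\tau_k$ by $Y_k\mapsto r_k\psi_k$. The series $\Phi^*=\Phi\prod_kr_k^q$ is the image of an element $\sum_\bj P_\bj\omega_\bj$, where the $\omega_\bj\in\mathcal A$ do not depend on $\Lambda$. Let $\sum_iQ_iT^i$ be the characteristic polynomial of this element over $K[X]$, and let $Q=Q_{i_0}$ be its lowest nonzero coefficient. Since $\Phi^*\neq0$, the Cayley--Hamilton theorem gives
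\[
Q=-\Phi^*\sum_{i>i_0}Q_i\,(\Phi^*)^{i-i_0-1}.
\]
This is an identity of analytic functions on the polydisc of Step 2. By Step 3, the derivative $\partial^\beta Q$ vanishes at the point $(t_k)_k$ whenever \eqref{index} holds. Each $Q_i$ is a polynomial of degree at most $\Delta$ in the $P_\bj$, with coefficients in $K[X]$ that do not depend on $\Lambda$. Therefore
\[
\deg_{X_k}Q\leq2\Delta\Lambda/h_k,\qquad h(Q)=O(\rho\Lambda).
\]

\smallskip
\emph{Step 5: the zero estimate.}
By (b), there is a constant $C_1\geq1$, independent of $\rho$, the $n_l$ and $\Lambda$, such that the degree of $Q$ in the $j$th block of variables is at most $d_j=\lceil C_1\Lambda/H_j\rceil$. We have $d_jH_j\leq2C_1\Lambda$. So a multi-index whose order in the $j$th block is $b_j$ satisfies \eqref{index} as soon as $\sum_jb_j/d_j<\delta/(2C_1)$.

Let $C_0=C_0(p,\delta/(2C_1))$ be the constant of Proposition \ref{product}. It does not depend on $\rho$. By \eqref{choice}, we have $d_j/d_{j+1}\geq1/(2\rho)\geq C_0$ for small $\rho$, and $d_1=O(\rho\Lambda)$. Hence for some $j$, the $j$th block of $(t_k)_k$ is a zero of a nonzero polynomial $G$ over $K$ with
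\[
\deg G\leq C_0,\qquad h(G)\leq\frac{C_0(d_1+h(Q))}{d_j}=O(\rho H_j).
\]
Since $n_1\geq1/\rho$, this contradicts the freeness in (b) when $\rho$ is small enough.
\end{proof}

\section{Proofs of Main Theorems}

Let $f$, $a$, $\Gamma$, $c_1,\dots,c_r$, $C$ and $\epsilon$ be as in Theorem \ref{thm: main}, except that we allow $f$ to be special. We use the notation of Section \ref{bottcher}. In the next three lemmas we assume that, for infinitely many $n$, the inequality \eqref{eq: main} fails for some $C$-chain in $\Gamma^r$. We choose one such chain for each of these $n$. We pass freely to infinite subsequences, and we often omit $n$ from the notation.

\begin{lem}\label{normal form}
There are $m\geq0$, $c\in K^\times$ and $0<\eta\leq\min(1,\eta_0)$ such that, for infinitely many $n$,
\begin{equation}\label{factorization}
x_n=cu(1+t_1)\cdots(1+t_m)(1+V),
\end{equation}
where $u\in\Gamma$ and $t_1,\dots,t_m,V\in K$ depend on $n$ and satisfy:
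\begin{itemize}
\item[(i)] $h(u)=O(d^n)$, $h(V)=O(d^n)$, and $|V|\leq|x_n|^{-\eta}$;
\item[(ii)] $h(t_j)\to\infty$ and $h(t_j)=o(d^n)$ for all $j$, and $h(t_j)=o(h(t_{j+1}))$ for $j<m$;
\item[(iii)] $t_1,\dots,t_m$ and $V$ are $\eta$-small.
\end{itemize}
\end{lem}

\begin{proof}
By Northcott's theorem, we may assume that each quotient $u_i/u_j$ is constant or has height tending to infinity. In the second case $|\log|u_i/u_j||\to\infty$, by the definition of a chain. Combine the terms whose quotients are constant, and delete the terms whose coefficient is zero. At least one term remains, since the sum is asymptotic to $x_n$. After renumbering and passing to a subsequence, we have $c_i\neq0$ and $|u_{i+1}/u_i|\to0$ for all $i$. Put $c=c_1$ and $u=u_1$. Then $x_n/(cu)\to1$, so $h(u)\leq C\log|u|=O(d^n)$.

For $i\geq2$, put $z_i=c_iu_i/(cu)$ and $\lambda_i=-\log|z_i|$. Then $\lambda_i\to\infty$ and $h(z_i)=O(\lambda_i)$. We may assume that the ratios $\lambda_i/\lambda_{i+1}$ and $\lambda_i/d^n$ converge in $[0,\infty]$. Divide the indices $i\geq2$ with $\lambda_i=o(d^n)$ into maximal intervals $I_1,\dots,I_m$, in increasing order, on which the $\lambda_i$ have bounded ratios. Put
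\[
\Pi_j=1+\sum_{i\in I_1\cup\dots\cup I_j}z_i,\qquad t_j=\frac{\Pi_j}{\Pi_{j-1}}-1,
\]
with $\Pi_0=1$. If $i$ is the first index in $I_j$, then $t_j/z_i\to1$ and $h(t_j)=O(\lambda_i)$. By \eqref{liouville}, we get $h(t_j)\asymp\lambda_i\asymp-\log|t_j|$. This proves (ii), and it proves (iii) for the $t_j$ if $\eta$ is small.

Define $V$ by \eqref{factorization}. Then $h(V)=O(d^n)$. The terms $z_i$ omitted from $\Pi_m$ have $\lambda_i\gg d^n$. Together with the failure of \eqref{eq: main}, this gives $|V|\leq|x_n|^{-\eta}$ for some $\eta>0$. After decreasing $\eta$ again, $V$ is $\eta$-small.
\end{proof}

\begin{lem}\label{no small gaps}
In Lemma \ref{normal form} we have $m=0$.
\end{lem}

\begin{proof}
Suppose that $m\geq1$. After passing to a subsequence, we are in one of two cases.
\begin{itemize}
\item[(A)] The sequence $(x_n,V)$ is free. In this case put $B=1$.
\item[(B)] There is an integer $B$ such that $G_n(x_n,V)=0$ for nonzero polynomials $G_n\in K[X,Y]$ of degree at most $B$ and height $o(d^n)$.
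\end{itemize}
Only now do we choose an iterate. Fix $k$ such that
\[
q=d^k\geq2(24gB^2/\eta)^{m+2}.
\]
Put $y=x_{n-k}$ and $t=1/y$. Then $h(t)\asymp d^n$, and $t$ is $\eta$-small by \eqref{eta0}. Write $f^k(X)=\alpha X^qF(1/X)$, where $F\in K[X]$ and $F(0)=1$. Since $\Gamma/\Gamma^q$ is finite, we may assume that $u=u_0\omega^q$, with $u_0$ fixed and $\omega\in\Gamma$. With $c'=cu_0/\alpha$, equation \eqref{factorization} becomes
\begin{equation}\label{kummer}
\Bigl(\frac y\omega\Bigr)^q=c'(1+t_1)\cdots(1+t_m)\,\frac{1+V}{F(t)}.
\end{equation}
We will apply Proposition \ref{criterion} with $D=B^2$. In both cases, $t_1,\dots,t_m$ form the first $m$ blocks, each with exponent $e_j=1$ and series $(1+\tau)^{1/q}$. It remains to describe the last block. To check (d) for a series $\psi$, it suffices to check that $\tilde\psi^q\in K[[Z]]$, because $\tilde\psi(0)=1$.

\smallskip
\emph{Case} (A). We have $h(V)\asymp d^n$, as one sees by applying freeness to the polynomial $Y-V$. The sequence $(t,V)$ is also free. Indeed, a nonzero polynomial vanishing at $(t,V)$ gives a nonzero polynomial $G$ of the same height vanishing at $(y,V)$. The resultant of $G(T,Y)$ and $f^k(T)-X$ with respect to $T$ is nonzero and vanishes at $(x_n,V)$. If $G$ has bounded degree, this resultant has bounded degree and height $O(h(G)+1)$.

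We take $(t,V)$ as the last block, with exponents $1$ and series $F(\tau)^{-1/q}$ and $(1+\tau)^{1/q}$. Assumptions (a)--(e) hold.

\smallskip
\emph{Case} (B). The nonzero polynomial $X^{qB}G_n(f^k(1/X),Y)$ vanishes at $(t,V)$. Let $R\in K[X,Y]$ be an irreducible factor that vanishes there. It has bounded degree and height $o(d^n)$, and $\deg_YR\leq B$. By \eqref{root}, for large $n$ the polynomial $R$ involves $Y$, and neither its leading coefficient nor its discriminant with respect to $Y$ vanishes at $t$. So $V$ is a simple root of $R(t,Y)$. There is thus a unique series $\tilde V\in\C_v[[Z]]$ with $\tilde V(0)=V$ and $R(t+Z,\tilde V)=0$, and its coefficients lie in $K$.

Next consider the Puiseux expansions at $X=0$ of the roots of $R(X,Y)$. Each lies in $E((\tau))$, where $\tau^e=X$ for some $e\leq B$, and where $[E:K]\leq B$. The last bound holds because the Galois conjugates of an expansion are again roots. A nonzero expansion has the form $\tau^\nu\varphi(\tau)$, where $\varphi$ is a power series with $\varphi(0)\neq0$, and $|\nu|$ is bounded in terms of $\deg R$. Lemma \ref{eisenstein} gives $\sigma(\varphi)=o(d^n)$. Since $-\log|t|\asymp d^n$, all the expansions converge at $X=t$ for large $n$. Hence $V=\mathcal V(\theta)$ for one of the expansions $\mathcal V$ and some $\theta$ with $\theta^e=t$. We may assume that $e$ is independent of $n$.

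If $\mathcal V=\tau^\nu\varphi$ is nonzero, then $\log|\varphi(0)|=o(d^n)$ by \eqref{liouville}, and so
\[
\log|V|=\nu\log|\theta|+o(d^n).
\]
As $|V|\leq|x_n|^{-\eta}$, this forces $\nu>0$. Thus $\mathcal V\in\tau E[[\tau]]$ in every case. We take $t$ alone as the last block, with exponent $e$, root $\theta$, and series
\[
\psi(\tau)=\Bigl(\frac{1+\mathcal V(\tau)}{F(\tau^e)}\Bigr)^{1/q}.
\]
We have $e[E:K]\leq D$. Assumption (c) holds with the polynomial $R(X,F(X)Y^q-1)$. Assumption (d) holds because
\[
\tilde\psi(Z)^q=\frac{1+\tilde V(Z)}{1+V}\cdot\frac{F(t)}{F(t+Z)}\in K[[Z]].
\]
So (a)--(e) hold in this case too.

\smallskip
In both cases, \eqref{kummer} shows that $y/\omega$ is the product of the values of our series and a $q$th root $\gamma$ of $c'$. Along a subsequence $\gamma$ is constant. Since $y/\omega\in K$, this contradicts Proposition \ref{criterion}.
\end{proof}

\begin{lem}\label{one term}
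The series $\chi$ is a Laurent polynomial, and some positive power of $\Theta$ lies in $\Gamma$.
\end{lem}

\begin{proof}
By Lemmas \ref{normal form} and \ref{no small gaps}, we have $x_n=cu(1+O(|x_n|^{-\eta}))$ for infinitely many $n$. Fix an integer $L\geq g(1+1/\eta_0)$. Let $q=d^k$ be any power of $d$ with $\eta q>L+2$. Implied constants in this proof may depend on $k$, but $L$ does not.

As before, put $y=x_{n-k}$ and assume that $u=u_0\omega^q$, with $u_0$ fixed and $\omega\in\Gamma$. Then $|\omega|\asymp|y|$ and $h(\omega)=O(d^n)$. We have $\phi(y)^q=\phi(x_n)=x_n/\alpha_1+O(1)$. Taking $q$th roots and passing to a subsequence, we get
\[
\phi(y)=\gamma\omega\bigl(1+O(|\omega|^{-\eta q})\bigr)
\]
for a fixed $\gamma\in\Kbar^\times$. Applying $\chi$ gives
\begin{equation}\label{expansion}
y=\chi(\gamma\omega)+O(|\omega|^{1-\eta q}).
\end{equation}

Let $\Sigma$ be a finite set of places, containing $v$ and the archimedean places, such that all $x_n$ are $\Sigma$-integers and $\Gamma$ consists of $\Sigma$-units. Consider the vectors
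\[
\bx=(y,\omega,1,\omega^{-1},\dots,\omega^{-L}),
\]
with coordinates named $Y,W_1,W_0,\dots,W_{-L}$. At each place of $\Sigma$ use the coordinate forms, except that at $v$ we replace $Y$ by $Y-\sum_{j=-L}^1\alpha_j\gamma^jW_j$. By \eqref{expansion}, this form is $O(|\omega|^{-L-1})$ at $\bx$. The coordinates $\omega^j$ contribute $1$ to the double product in Proposition \ref{subspace}, by the product formula. Since $N_v\geq1/g$ and $h(y)\leq\eta_0^{-1}\log|y|$, the logarithm of the double product is at most
\[
-N_v(L+1)\log|\omega|+h(y)+O(1)\leq-\log|\omega|+O(1).
\]
Also $h(\bx)=O(\log|\omega|)$. So infinitely many of the vectors $\bx$ satisfy one nontrivial linear relation. This relation involves $y$, because $|\omega|\to\infty$. Thus $y=\sum_{j=-L}^1b_j\omega^j$ for infinitely many $n$, with fixed $b_j\in K$.

By \eqref{expansion}, the convergent Laurent series $\chi(\gamma W)-\sum_jb_jW^j$ is $O(|W|^{1-\eta q})$ along a sequence tending to infinity. Its coefficients with $j>1-\eta q$ therefore vanish. So $b_j=\alpha_j\gamma^j$ for $-L\leq j\leq1$, and $\alpha_j=0$ for $1-\eta q<j<-L$. As $q$ is arbitrarily large, $\alpha_j=0$ for all $j<-L$. Thus $\chi$ is a Laurent polynomial.

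It follows that $y=\chi(\gamma\omega)$ exactly, and so $\phi(x_{n-k})\in\gamma\Gamma$ for infinitely many $n$. By \eqref{theta}, the quotient of two of these numbers is a positive power of $\Theta$ that lies in $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
If the conclusion fails, then $\chi$ is a Laurent polynomial by Lemma \ref{one term}. By Section \ref{bottcher}, $f$ is special, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: digits}]
Each digit change involves a nonzero digit, and each digit is involved in at most two changes. So it suffices to prove the second assertion. Take $K=\Q$ with its real place, and let $\Gamma$ be generated by $b$. The orbit is an infinite set of integers, so $|x_n|\to\infty$.

Suppose that for infinitely many $n$, the leading $\lceil\epsilon\ell_n\rceil$ digits of $|x_n|$ consist of at most $r$ runs of equal digits. A run of the digit $c$ in the positions $j$ with $e'\leq j<e$ contributes $c(b^e-b^{e'})/(b-1)$. Hence, for large $n$ in this set,
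\[
\Bigl|x_n-\sum_{i=1}^{2r}c_ib^{e_i}\Bigr|<b^{(1-\epsilon)\ell_n}\leq(b|x_n|)^{1-\epsilon}<|x_n|^{1-\epsilon/2}.
\]
The rational numbers $c_i$ belong to a finite set, so we may assume that they are fixed. By Lemma \ref{one term}, $\chi$ is a Laurent polynomial and $\Theta^i=b^j$ for some $i\geq1$. Since $|\Theta|>1$, we have $j\geq1$.

The second equation in \eqref{theta} is now an identity between algebraic numbers. At a place above a prime factor of $b$, the powers of $\Theta$ tend to $0$ while the integers $x_n$ stay bounded. So $\chi$ has no negative powers of $W$, and is linear. Therefore $f(x)=\alpha(x-\beta)^d+\beta$ and $\phi(x)^{d-1}=\alpha(x-\beta)^{d-1}$ for some $\alpha,\beta$. It follows that
\[
\bigl(\alpha(a-\beta)^{d-1}\bigr)^{d^{n_0}}=\Theta^{d-1},
\]
and we are in the excluded case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: sums}]
The orbit of $a$ is integral outside a finite set of places, and it has unbounded height by Northcott's theorem. So it is unbounded at some place $v$, and then $|x_n|\to\infty$. If $|b|=1$, the sums $\sum c_ib^{e_i}$ are bounded at $v$ and the assertion is clear. Otherwise every tuple of powers of $b$ is a $C$-chain with $C=h(b)/|\log|b||$, and Theorem \ref{thm: main} applies.
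\end{proof}

\section{The special case}

When $f$ is special, $\chi$ is a Laurent polynomial and the number $\Theta$ of Section \ref{bottcher} is algebraic. The validity of \eqref{eq: main} then depends only on how $\Theta$ is related to $\Gamma$.

\begin{thm}\label{thm: special}
Let $f\in K[x]$ be special, let $a\in K$ satisfy $|f^n(a)|\to\infty$, and let $\Gamma$ be a finitely generated subgroup of $K^\times$.
\begin{itemize}
\item[(a)] If no positive power of $\Theta$ lies in $\Gamma$, then the conclusion of Theorem \ref{thm: main} holds.
\item[(b)] If some positive power of $\Theta$ lies in $\Gamma$, then there are $c\in\Kbar^\times$ and $C>0$ such that, for infinitely many $n$, we have $f^n(a)=cu+O(1)$ for a $C$-chain $(u)$ of length one in $\Gamma$.
\end{itemize}
\end{thm}

\begin{proof}
Part (a) follows from Lemma \ref{one term}. For (b), let $\Theta^i=u_0\in\Gamma$ with $i\geq1$. Choose $j$ such that $d^{n-n_0}\equiv j\pmod i$ for infinitely many $n$. For these $n$, equation \eqref{theta} gives
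\[
x_n=\alpha_1\Theta^j\,u_0^{(d^{n-n_0}-j)/i}+O(1).
\]
Since $|u_0|>1$, we may take $c=\alpha_1\Theta^j$ and $C=h(u_0)/\log|u_0|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} P.-G. Becker and W. Bergweiler, \emph{Transcendency of local conjugacies in complex dynamics and transcendency of their values}, Manuscripta Math. \textbf{81} (1993), 329--337.

\bibitem{BBM} M. A. Bennett, Y. Bugeaud, and M. Mignotte, \emph{Perfect powers with few binary digits and related problems, II}, Math. Proc. Cambridge Philos. Soc. \textbf{153} (2012), 525--540.

\bibitem{BiBo} Yu. Bilu and A. Borichev, \emph{Remarks on Eisenstein's theorem}, J. Aust. Math. Soc. \textbf{94} (2013), 158--180.

\bibitem{Bo} E. Bombieri, \emph{On the Thue--Siegel--Dyson theorem}, Acta Math. \textbf{148} (1982), 255--296.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

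\bibitem{CZ1} P. Corvaja and U. Zannier, \emph{On the Diophantine equation $f(a^m,y)=b^n$}, Acta Arith. \textbf{94} (2000), 25--40.

\bibitem{CZ2} P. Corvaja and U. Zannier, \emph{$S$-unit points on analytic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005), 76--92.

\bibitem{CZ3} P. Corvaja and U. Zannier, \emph{Finiteness of odd perfect powers with four nonzero binary digits}, Ann. Inst. Fourier \textbf{63} (2013), 715--731.

\bibitem{DGKNTY} L. DeMarco, D. Ghioca, H. Krieger, K. D. Nguyen, T. J. Tucker, and H. Ye, \emph{Bounded height in families of dynamical systems}, Int. Math. Res. Not. (2019), 2453--2482.

\bibitem{DP} B. Dwork and A. J. van der Poorten, \emph{The Eisenstein constant}, Duke Math. J. \textbf{65} (1992), 23--43.

\bibitem{Ev} J.-H. Evertse, \emph{An explicit version of Faltings' product theorem and an improvement of Roth's lemma}, Acta Arith. \textbf{73} (1995), 215--248.

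\bibitem{Fa} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. (2) \textbf{133} (1991), 549--576.

\bibitem{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. \textbf{116} (1994), 109--138.

\bibitem{FZ} C. Fuchs and U. Zannier, \emph{Composite rational functions expressible with few terms}, J. Eur. Math. Soc. \textbf{14} (2012), 175--208.

\bibitem{MR} D. McKinnon and M. Roth, \emph{Seshadri constants, Diophantine approximation, and Roth's theorem for arbitrary varieties}, Invent. Math. \textbf{200} (2015), 513--583.

\bibitem{Re} G. R\'emond, \emph{Sur le th\'eor\`eme du produit}, J. Th\'eor. Nombres Bordeaux \textbf{13} (2001), 287--302.

\bibitem{SS} H. G. Senge and E. G. Straus, \emph{PV-numbers and sets of multiplicity}, Period. Math. Hungar. \textbf{3} (1973), 93--100.

\bibitem{Si} J. H. Silverman, \emph{Integer points, Diophantine approximation, and iteration of rational maps}, Duke Math. J. \textbf{71} (1993), 793--829.

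\bibitem{St} C. L. Stewart, \emph{On the representation of an integer in two different bases}, J. Reine Angew. Math. \textbf{319} (1980), 63--72.

\bibitem{Vo} P. Vojta, \emph{Roth's theorem with moving targets}, Amer. J. Math. \textbf{118} (1996), 989--996.

\end{thebibliography}

\end{document}
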